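\documentclass[11pt]{amsart}
\title{Torsion primes of elliptic curves: heights, Hecke correspondences and typical degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\gal}{\mathfrak{g}}
\newcommand{\ra}{\rightarrow}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
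\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\dia}[1]{\langle #1 \rangle}

\begin{document}

\begin{abstract}
Let $S(d)$ be the set of primes that occur as the order of a rational point on an elliptic curve over a number field of degree $d$. Its elements are conjectured to be at most roughly linear in $d$. We prove this, up to logarithms, for typical $d$: for every prime $p$, the number of $d \leq Z$ that are prime or coprime to $p-1$ and satisfy $p \in S(d)$ is $O(Z^2 (\log p)^A/p)$. In particular $\# S(d) \leq d (\log d)^{A+2}$ for almost all primes $d$. The results are unconditional, and no restriction is placed on the elliptic curves. They follow from a bound for the total height of low degree points on $X_1(p)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\noindent
This paper belongs to the study of how torsion on elliptic curves grows with the degree of the ground field, as pursued in \cite{Merel}, \cite{HS}, \cite{CCRS}, \cite{CP}, \cite{Clark}, \cite{DKSS}, \cite{DS}.

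\subsection{Torsion Primes}
For $d \in \Z^+$, let $S(d)$ be the set of primes $p$ for which some elliptic curve over some degree $d$ number field has a rational point of order $p$. The standing bound is the following.

\begin{thm}[Merel \cite{Merel}, Oesterl\'e {\cite[\S 6]{DKSS}}]
\label{OESTERLE}
If $p \in S(d)$, then $p \leq (3^{d/2}+1)^2$.
\end{thm}

\begin{remark}
Here is how Theorem \ref{OESTERLE} sits among other results.
\begin{itemize}
\item[a)] The classification of torsion groups has now reached degree $6$ \cite{Najman}, and there is a new proof that $S(d)$ is finite \cite{Yap}.
\item[b)] Far more is known under complex multiplication (CM). Clark \cite{Clark} determines the degrees of the CM points on $X_1(M,N)$ for CM fields of discriminant less than $-4$, and Clark-Pollack \cite{CP} bound CM torsion in degree $d$ by $O(d \log \log d)$. For integral $j$-invariants, Hindry-Silverman \cite{HS} obtain $O(d \log d)$. The bound $O(d \log \log d)$ is conjectured for all elliptic curves \cite{CCRS}.\footnote{A nearly optimal general bound was claimed in the preprint \cite{Wagener}. Later work such as \cite{DS} treats the problem as open, and we make no use of this claim.}
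\item[c)] Derickx-Stoll \cite{DS} show that $\max S(d) \leq 3d+1$ for large $d$, assuming conjectures on the scarcity of newforms of unexpectedly high analytic rank.
\end{itemize}
\end{remark}

\subsection{Our Goal}
For a given $p$, Theorem \ref{OESTERLE} excludes degrees up to about $\log p$, whereas the conjecture excludes degrees up to about $p$. We aim to reach the conjectural range for almost all degrees.

\begin{thm}
\label{MAIN}
There is an absolute constant $A \geq 1$ such that for all primes $p$ and all $Z \geq 1$,
\[ \# \{ d \leq Z \mid d \text{ is prime or } \gcd(d,p-1) = 1, \text{ and } p \in S(d) \} \ll \frac{Z^2 (\log p)^A}{p}. \]
\end{thm}

\begin{cor}
\label{MAINCOR}
With $A$ as above, the following hold.
\begin{itemize}
\item[a)] If $2 \leq Z \leq p/(\log p)^{A+2}$, the proportion of primes $d \leq Z$ with $p \in S(d)$ is $O(1/\log p)$.
\item[b)] For $Z \geq 2$ we have
\[ \sum_{d \leq Z, \ d \text{ prime}} \# S(d) \ll Z^2 (\log Z)^A. \]
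Thus $\# S(d) \leq d (\log d)^{A+2}$ for all $d$ in a set of primes of relative density $1$.
\end{itemize}
\end{cor}
\noindent
This falls short of the conjecture in two ways: a sparse set of degrees is left over, and composite degrees having a factor in common with $p-1$ are not treated. See \S \ref{COMMENTS}.

\subsection{Transition to Plain Points}
We call two noncuspidal points of $X_1(p)(\overline{\Q})$ \textbf{isogenous} if their elliptic curves are isogenous over $\overline{\Q}$. A noncuspidal closed point is \textbf{plain} if no two of its geometric points are isogenous. Two closed points are isogenous if they contain isogenous geometric points. We write $h$ for the absolute logarithmic height of the $j$-invariant.

For the degrees in Theorem \ref{MAIN} it is enough to consider plain points (Lemma \ref{PLAIN}), and for these we have the following result.

\begin{thm}
\label{COUNT}
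There is an absolute constant $A$ with the following property. Let $p$ be a large prime, let $d \leq p/(\log p)^A$, and let $D_1,\ldots,D_R$ be pairwise nonisogenous plain closed points of $X_1(p)_{/\Q}$ of degree at most $d$. Then
\[ \sum_{i=1}^R \deg(D_i) h(D_i) \ll p d^2 (\log p)^A. \]
Each term of the sum is $\gg p^2$, so $R \ll d^2 (\log p)^A/p$.
\end{thm}
\noindent
The proof has four parts.
\\ \\
Step 1: We compare the N\'eron-Tate pairing on $J_1(p)$ with arithmetic intersection numbers, as in Mumford's gap principle \cite{Mumford}. A point of degree $d \leq p/(\log p)^2$ has height $\gg p^2/d$, which is large enough to dominate the errors.
\\ \\
Step 2: Kato's theorem and the functional equation give a Hecke operator $t$, with nonnegative real coefficients and degree about $p$, that nearly kills $J_1(p)(\Q)$. On the other hand $\dia{x,tx} \gg h(x)$. So a plain point $x$ must have unusually large intersection with the divisors $ty$, for $y$ among its other conjugates. Rank zero quotients have been central since Mazur and Merel, and Parent \cite{Parent} has combined them with Arakelov theory to bound heights of quadratic points on $X_0(p)$.
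\\ \\
Step 3: A curve over $\Q$ on $X_1(p)^2$ with no special or fibral component has degree at least about $p^2$. Here we combine the spectral approach to gonality of Li-Yau \cite{LY} and Abramovich \cite{Abramovich} with Edixhoven's idea \cite{Edixhoven} that a curve contained in its Hecke translate is special.
\\ \\
Step 4: The pairs found in Step 2 are zeros of an auxiliary function of Thue-Siegel type, whose proportions are those of Vojta's construction \cite{Vojta}. They are also zeros of a Hecke translate of this function. Step 3 allows us to count them by the arithmetic B\'ezout theorem.

\subsection{Contents}
Section 2 sets up the modular curve and reduces us to plain points. Sections 3 through 6 carry out the four steps in order. The central result is Theorem \ref{GCD}, an averaged bound for generalized greatest common divisors in the sense of \cite{Silverman}. Section 7 deduces the results stated above.
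\\ \\
Through \S 7.1, $p$ is a sufficiently large prime. Implied constants are absolute. We write $U \lesssim V$ or $U = \tO(V)$ for $|U| \ll V (\log p)^{O(1)}$, with an absolute exponent. As usual $\sigma_0(n)$ and $\sigma(n)$ are the number and the sum of the divisors of $n$, and $\psi(n) \coloneqq n \prod_{\ell \mid n}(1+1/\ell)$.

\section{Points of Low Degree on $X_1(p)$}

\subsection{An integral model}
Let $\XX_{/\Z}$ classify generalized elliptic curves with an embedding $\iota$ of $\mu_p$ in the smooth locus that meets every component. This scheme is smooth with geometrically irreducible fibers, is proper over $\Z[1/p]$, and satisfies the $q$-expansion principle \cite[\S\S 9.3, 12.3]{DI}. We identify $X_1(p)$ with its generic fiber $X$ by
\[ (E,P) \mapsto (E/\dia{P}, \ \mu_p \cong E[p]/\dia{P}). \]
A point $\tau$ of the upper half plane $\HH$ gives $\C/(\Z+\Z\tau)$ with $\iota(e^{2\pi i/p}) = 1/p$. From now on $j$ and $h$ refer to the curve carrying $\iota$. By (\ref{PAZUKI}) below, this choice does not affect Theorem \ref{COUNT}. Put $\nu \coloneqq \deg j = (p^2-1)/2$, and let $J$ be the Jacobian of $X$.
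\\ \\
The $\frac{p-1}{2}$ cusps of width $1$ are disjoint sections of $\XX$. They are permuted simply transitively by the diamond operators $\dia{a}: (E,\iota) \mapsto (E,a\iota)$, $a \in \F_p^{\times}/\{\pm 1\}$. Let $\cc_1$ be their sum, and let $\cc_p$ be the closure of the sum of the cusps of width $p$. For $u \coloneqq \Delta(p\tau)/\Delta(\tau)$ and $\omega \coloneqq \Delta(\tau)(dq/q)^6$, we have on $\XX$
\begin{equation}
\label{DIVISORS}
j^*\infty = \cc_1 + p\cc_p, \qquad \dv u = (p-1)(\cc_1-\cc_p), \qquad \dv \omega = j^*\infty - 6(\cc_1+\cc_p).
\end{equation}
There are no vertical components, since the $q$-expansions have leading coefficient $1$.
\\ \\
Let $\YY$ be the set of noncuspidal points of $X(\overline{\Q})$ that extend to $\XX(\overline{\Z})$. The condition is that at every place above $p$ the stable reduction is ordinary or multiplicative, with $\iota(\mu_p)$ in the formal group.

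\subsection{Hecke correspondences}
For $p \nmid n$, let $T_n$ send $(E,\iota)$ to the sum of its quotients by all subgroups of order $n$, and let $S_n$ be the sum over cyclic subgroups only. These correspondences are defined over $\Q$, are \'etale away from the cusps, and preserve $\YY$. Their degrees are $\sigma(n)$ and $\psi(n)$. The transpose of $T_n$ is $T_n^{\vee} = \dia{n}^{-1}T_n$, and
\begin{equation}
\label{HECKE}
T_n = \sum_{e^2 \mid n} \dia{e} S_{n/e^2}, \qquad T_m T_n = \sum_{r \mid \gcd(m,n)} r \dia{r} T_{mn/r^2}.
\end{equation}
The modular polynomial $\Phi_r$ is monic in each variable, with integer coefficients of size $\exp(O(\psi(r) \log 2r))$ \cite{Cohen}. Hence at every place $v$ we have
\begin{equation}
\label{COHEN}
\sum_{z' \in T_n z} \log^+ |j(z')|_v \leq \sigma(n) \log^+|j(z)|_v + O(\sigma(n) \log 2n),
\end{equation}
with no error term when $v$ is finite. If $x,y$ are related by an isogeny of degree $n$, then \cite{Pazuki}
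\begin{equation}
\label{PAZUKI}
h(y) = h(x) + O(\log 2n).
\end{equation}

\subsection{Reduction to the plain case}

\begin{lemma}
\label{LOWDEG}
Let $x \in X(K)$ be noncuspidal, with $d \coloneqq [K:\Q] \leq p/(\log p)^2$. Then $x \in \YY$, and $x$ meets $\cc_1$ at some finite place. In particular $x$ is not a CM point.
\end{lemma}
\begin{proof}
Let $x$ come from $(E,P)_{/K}$. At a place above $p$, the curve $E$ becomes semistable over a field of absolute ramification index at most $6d < p-1$, so $P$ is not in the formal group. Thus the reduction is not supersingular, and the $p$-torsion of the formal group maps onto $E[p]/\dia{P}$. So $x \in \YY$.

For the rest we use the argument of \cite{HS}. Suppose $x$ never meets $\cc_1$. Then at each potentially multiplicative place, $P$ lies in the subgroup $\mu_p$ of the Tate curve. Hence the N\'eron local heights $\lambda_v$ of $E$ are nonnegative on $\dia{P} \setminus \{0\}$ at all finite places.

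Let $v_0$ be an archimedean place maximizing $|j(E)|_v$, and put $L \coloneqq \max(1,\log|j(E)|_{v_0})$. By the pigeonhole principle and \cite[Lemma 5]{Petsche}, there are $N \geq p/576$ multiples of $P$ whose differences all satisfy $\lambda_{v_0} \geq L/288$. At any archimedean place, the sum of $\lambda_v$ over these differences is at least $-O(N(\log N + L))$ \cite[Lemma 4]{Petsche}. Torsion points have height zero, so $N^2 L \ll dN(\log N + L)$. This gives $p \ll d \log p$, a contradiction.
\end{proof}
\noindent
The next proof uses the isogeny trees of Elkies \cite{Elkies}, much as Cremona-Najman do in \cite{CN}.

\begin{lemma}
\label{PLAIN}
Let $d \leq p/(\log p)^2$ be prime or coprime to $p-1$. If $p \in S(d)$, then $X$ has a plain closed point of degree dividing $d$.
\end{lemma}
\begin{proof}
By Theorem \ref{OESTERLE} we have $d > 2$, so $d$ is odd. Let $E_{/K}$ have a point of order $p$, with $[K:\Q] = d$. By Lemma \ref{LOWDEG} it has no CM. Let $k \subset K$ be the fixed field of the stabilizer in $\gal_{\Q} \coloneqq \operatorname{Aut}(\overline{\Q})$ of the isogeny class of $E$. Every $k$-rational point of $X$ in this isogeny class is plain of degree $[k:\Q]$, so it suffices to find one.
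\\
Step 1: The isogeny class is the restricted product of its $\ell$-isogeny trees. On each tree $\gal_k$ has an orbit of odd size, so it fixes a vertex. For almost all $\ell$ it fixes the vertex of $E$. Thus $E$ is isogenous over $\overline{\Q}$ to a curve $(E_0)_{/k}$. Over $K$, the semisimplification of $E_0[p]$ is $\xi \oplus \xi\chi$, where $\xi^2 = 1$ and $\chi$ is the cyclotomic character.
\\
Step 2: Let $C \subset E_0[p]$ be a $\gal_K$-stable line, and let $G$ be the projective image of $\gal_k$. The $G$-orbit of $C$ has odd size less than $p$. We claim that it is a single point.

If $p \mid \# G$, an element of order $p$ fixes the orbit pointwise and has only one fixed line. Otherwise, note that $\gal_K$ supplies an element of $G$ of order at least $(p-1)/d > 5$ that fixes $C$. By Dickson's classification $G$ is cyclic or dihedral, so the orbit consists of at most the two eigenlines of this element. The claim follows, so $C$ is $k$-rational.
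\\
Step 3: By Mazur's isogeny theorem \cite{Mazur} we have $k \neq \Q$. So if $d$ is prime then $k = K$, and we are done. Suppose $\gcd(d,p-1) = 1$. After replacing $(E_0,C)$ by $(E_0/C,E_0[p]/C)$ if necessary, the character $\lambda$ of $\gal_k$ on $C$ restricts to $\xi$. The order of $\lambda^2$ divides both $[K:k]$ and $p-1$, so $\lambda^2 = 1$. A quadratic twist of $E_0$ therefore has a $k$-rational point of order $p$.
\end{proof}

\section{The Height Pairing}

\subsection{A Green's function}
Write a noncuspidal $z \in X(\C)$ as $\gamma\tau$, with $\gamma \in \SL_2(\Z)$ and $\tau$ in the standard fundamental domain. For $e \in \{1,p\}$, put $\rho_e(z) \coloneqq 2\pi \Imm(\tau)/e$ if the cusp $\gamma\infty$ has width $e$, and $\rho_e(z) \coloneqq 0$ otherwise. Put $\rho \coloneqq \rho_1+\rho_p$. The expansion of $j$ and the product formula for $\Delta$ give
\begin{equation}
\label{RHO}
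\log^+|j| = \rho_1 + p\rho_p + O(1), \qquad -\log|u| = (p-1)(\rho_1-\rho_p) + O(p).
\end{equation}
The region $\rho \geq 20$ consists of disjoint \textbf{cusp discs}, each with a coordinate $q$ such that $|q| = e^{-\rho}$. On the \textbf{thick part} $\rho \leq 40$, the hyperbolic injectivity radius is $\gg 1$. Let $\delta$ be the hyperbolic distance on $\Gamma_1(p) \backslash \HH$.
\\ \\
Fix a smooth probability measure $\mu_0$ on the $j$-line, supported in a small disc in the interior of the fundamental domain on which $\Imm \tau < 2$. Put $\mu \coloneqq j^*\mu_0/\nu$. By Selberg \cite{Selberg}, the nonzero spectrum of the Laplacian on $\Gamma_1(p) \backslash \HH$ lies in $[3/16,\infty)$. Since $\mu$ is at most $O(1/\nu)$ times hyperbolic area, every Lipschitz function $f$ on $X(\C)$ satisfies
\begin{equation}
\label{POINCARE}
\operatorname{Var}_{\mu}(f) \ll p^{-2} \int |df|^2.
\end{equation}
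Let $G$ be the symmetric Green's function with $\frac{i}{\pi}\partial\overline{\partial}G(\cdot,z') = \mu - [z']$ and $\int G(\cdot,z') d\mu = 0$. It is invariant under the simultaneous action of a diamond operator, and for a nonzero rational function $f$ we have
\begin{equation}
\label{POISSON}
-\log|f(z)| = G(z,\dv f) - \int \log|f| d\mu, \qquad G(z,j^*\infty) = \log^+|j(z)| + O(1).
\end{equation}

\begin{lemma}
\label{GREEN}
There is $0 < \epsilon \ll p^{-2}\log p$ such that the following hold.
\begin{itemize}
\item[a)] We have $G \geq -\epsilon$.
\item[b)] For distinct noncuspidal $z,z'$ we have
\[ G(z,z') = \log^+ \frac{1}{\delta(z,z')} + O(1+\min(\rho(z),\rho(z'))). \]
\item[c)] We have $G(z,\cc_1) = \rho_1(z) + O(1)$. For each cusp $c$ in $\cc_1$ we have $G(c,\cc_1-c) = O(1)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $K_s$ be the hyperbolic heat kernel, let $V = \pi\nu/3$ be the area, and put
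\[ G_0 \coloneqq 2\pi\int_0^{\infty}(K_s - 1/V)ds. \]
On the thick part we have $2\pi \int_0^1 K_s ds = \log^+(1/\delta) + O(1)$, and by the spectral gap $|K_s - 1/V| \ll e^{-3s/16}$ for $s \geq 1$. Extending bilinearly to measures, we have $G(z,z') = G_0(z-\mu,z'-\mu)$. Indeed, as a function of $z$ the difference is harmonic, square integrable and of $\mu$-mean zero.

The function $G_0(z,\mu)$ is $O(1)$ on the thick part. It equals $1/\nu$ times its analogue in level one, so it is $O(1/\nu)$ on the support of $\mu$.
\\
a) Use $K_s \geq 0$ for $s \leq 20 \log p$ and the exponential decay for larger $s$. This proves the bound when both points lie in the support of $\mu$. Elsewhere $G$ is superharmonic in each variable, so the minimum principle applies.
\\
b) We have just seen this on the thick part. If $z,z'$ lie in the same cusp disc, the maximum principle in each variable gives
\begin{equation}
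\label{DISC}
G(z,z') = -\log|q(z)-q(z')| + O(1),
\end{equation}
which implies the claim. In the remaining case one point has $\rho > 40$ and the other lies outside its cusp disc. Then the maximum principle on the discs $\rho \geq 40$ gives $G = O(1)$.
\\
c) By (\ref{DIVISORS}), (\ref{RHO}) and (\ref{POISSON}) we have
\[ G(z,\cc_1+p\cc_p) = \rho_1(z)+p\rho_p(z)+O(1), \qquad G(z,\cc_1-\cc_p) = \rho_1(z)-\rho_p(z)+O(1). \]
Eliminating $\cc_p$ gives the first assertion. For the second, let $z \ra c$ and use (\ref{DISC}).
\end{proof}

\subsection{Arithmetic intersections}
Absolute values extend the usual ones on $\Q$, and sums over places are weighted by $[K_v:\Q_v]/[K:\Q]$ for a large enough number field $K$.

For distinct $x,y \in \XX(\overline{\Z})$, let $i_v(x,y)$ be $G(x,y)$ if $v$ is archimedean. If $v$ is finite with uniformizer $\pi_v$, let it be the intersection multiplicity times $-\log|\pi_v|_v$. For $x = y$ choose a local parameter $s$ at $x$, and put $i_v(x,x) \coloneqq \lim_{z \ra x}(i_v(z,x) + \log|s(z)|_v)$. Put $i \coloneqq \sum_v i_v$.

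Our sections all meet the same component of each fiber of a regular compactification of $\XX$. So on degree zero divisors supported in $\XX(\overline{\Z})$, the pairing $-i$ is the N\'eron-Tate pairing \cite{Gross}, with no vertical correction. We write $\dia{x,y}$ for the N\'eron-Tate pairing of $x-\infty$ and $y-\infty$, and extend it bilinearly. By the Manin-Drinfeld theorem, any cusp may replace $\infty$. The adjoint of $T_n$ is $T_n^{\vee}$.

For $x \in \YY$ and finite $v$, put $\rho_{e,v}(x) \coloneqq i_v(x,\cc_e)$. At archimedean places use the functions of \S 3.1. Summing over $v$ defines global quantities $\rho_1(x)$, $\rho_p(x)$ and $\rho(x)$.

\begin{prop}
\label{HEIGHTS}
Let $h \geq p$, and let $x,y \in \YY$ have height at most $h$.
\begin{itemize}
\item[a)] We have $\rho(x) \ll h/p$.
\item[b)] We have $i(x,y) = -\dia{x,y} + O(h/p^2)$. If $x \neq y$, then $\dia{x,y} \leq O(h/p^2)$.
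\item[c)] We have $\dia{x,x} = h(x)/6 + O(h/p + \log h)$.
\item[d)] If $x$ has degree $d \leq p/(\log p)^2$, then $d \, h(x) \gg p^2$.
\end{itemize}
\end{prop}
\begin{proof}
a) By (\ref{DIVISORS}), the identities (\ref{RHO}) hold exactly at finite places. Summing over all places and using the product formula, we get
\[ \rho_1(x) = \rho_p(x) + O(1) = \frac{h(x)}{p+1} + O(1). \]
b) Let $c,c'$ be cusps in $\cc_1$. Since $c-c'$ is torsion, $i(x,c)-i(x,c')$ does not depend on $x$. Averaging over the diamond orbit of $x$ shows that it is zero. So Lemma \ref{GREEN}c) gives
\begin{equation}
\label{CUSP}
i(x,c) = \frac{2}{p-1} i(x,\cc_1) = \frac{h(x)}{\nu} + O(1/p).
\end{equation}
Now average $\dia{x,y} = -i(x-c,y-c')$ over pairs $c \neq c'$. The average of $i(c,c') = G(c,c')$ is $O(1/p)$, which proves the first assertion. The second follows because $i(x,y) \geq -\epsilon$.
\\
c) We compute $-6i(x,x)$ using $\omega$ in place of $(ds)^6$, as the product formula permits. By (\ref{DIVISORS}), a finite place contributes $\log^+|j(x)|_v - 6\rho_v(x)$. By Lemma \ref{GREEN}b), an archimedean place contributes
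\[ -\log(|\Delta(\tau)| \Imm(\tau)^6) + O(1+\rho_v(x)) = \log^+|j(x)|_v - 6 \log \Imm \tau + O(1+\rho_v(x)). \]
By concavity, the weighted sum of the terms $\log \Imm \tau$ is $O(\log h)$. Now apply a) and b).
\\
d) By Lemma \ref{LOWDEG}, some cusp $c$ in $\cc_1$ has $i(x,c) \geq (\log 2)/d - \epsilon$. Apply (\ref{CUSP}).
\end{proof}

\section{A Positive Hecke Operator}

\subsection{Its action on rational points}
Put $\theta \coloneqq e^{-2\pi/\sqrt{p}}$, $M \coloneqq 2\sqrt{p}\log p$ and
\[ t \coloneqq \frac{2\pi}{\sqrt{p}} \sum_{m+n \leq M} \left( \frac{1}{m}+\frac{1}{n} \right) \theta^{m+n} T_m T_n^{\vee}. \]
Let $U_{m,n} \coloneqq \dia{n}^{-1}T_{mn}$. By (\ref{HECKE}) we have $t = \sum_{m+n \leq M} c_{m,n}U_{m,n}$, where
\begin{equation}
\label{COEFF}
0 \leq c_{m,n} = \frac{2\pi}{\sqrt{p}} \cdot \frac{m+n}{mn} \sum_{1 \leq r \leq M/(m+n)} \theta^{r(m+n)} \leq \frac{1}{mn}.
\end{equation}
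Thus $c_{1,1} \geq 1/2$ and $\deg t \ll M^2 \ll p(\log p)^2$.

\begin{prop}
\label{KILL}
On $J(\Q) \otimes \R$, the operator $t$ has N\'eron-Tate operator norm at most $p^{-8}$.
\end{prop}
\begin{proof}
The Hecke operators are commuting and normal. Kato's theorem \cite[Cor. 14.3]{Kato} says that the factor of $J$ attached to a newform $f$ has finitely many rational points if $L(f,1) \neq 0$. So each eigensystem on $J(\Q) \otimes \C$ comes from a weight two newform $f = \sum a_n q^n$ of level $p$ with $L(f,1) = 0$.

Put $\phi(y) \coloneqq f(iy/\sqrt{p})$ and $I \coloneqq \int_1^{\infty}\phi(y)dy$. The functional equation reads $\phi(1/y) = \zeta y^2 \overline{\phi(y)}$ with $|\zeta| = 1$, and the vanishing of $L(f,1)$ reads $I + \zeta\overline{I} = 0$. Multiplying by $\overline{\phi(1)}$ eliminates $\zeta$:
\[ 0 = I \overline{\phi(1)} + \overline{I}\phi(1) = \frac{\sqrt{p}}{2\pi} \sum_{m,n \geq 1} \left( \frac{1}{m}+\frac{1}{n} \right)\theta^{m+n} a_m \overline{a_n}. \]
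Since $|a_n| \leq 2n$, the eigenvalue of $t$ is $\ll \sum_{s > M} s^2\theta^s \ll p^{2-4\pi}$.
\end{proof}

\subsection{Its action on a single point}

\begin{prop}
\label{DIAGONAL}
If $x \in \YY$ is a non-CM point of height $h \geq p(\log p)^4$, then $\dia{x,tx} \geq h/13$.
\end{prop}
\begin{proof}
Fix $m,n$ with $m+n \leq M$, and put $r \coloneqq mn$. Let $U$ be $U_{m,n}$ with the identity correspondence removed, if it occurs. Since $x$ has no CM, it is not in $Ux$. We claim that
\begin{equation}
\label{FIXED}
i(x,Ux) \leq O\left(\sigma_0(r)\sqrt{r}\rho(x) + \sigma(r)\log h \right).
\end{equation}
Granting this, (\ref{COEFF}) and Proposition \ref{HEIGHTS} give
\[ \dia{x,tx} \geq \tfrac{1}{2}\dia{x,x} - \tO(h/\sqrt{p}) - O(p(\log p)^2 \log h) \geq h/13. \]
Step 1: The branches of $U$ on $\HH$ are given by nonscalar integer matrices $\gamma$ of determinant $mn$ that are congruent to $\left(\begin{smallmatrix} n & * \\ 0 & m \end{smallmatrix}\right)$ modulo $p$. As $m+n < p/2$, we have $|\operatorname{tr} \gamma| \geq m+n \geq 2\sqrt{mn}$. So $\gamma$ is not elliptic, and $U$ has no noncuspidal fixed points.

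A hyperbolic $\gamma$ has $(\operatorname{tr}\gamma)^2 - 4mn \geq 1$, hence translation length $\gg 1/p$. A parabolic $\gamma$ is $\SL_2(\Z)$-conjugate to translation by a nonzero multiple of $1/m$. So if $z$ has reduced representative $\tau$ and $z' \in Uz$, then
\begin{equation}
\label{DIST}
\delta(z,z') \gg 1/(p \Imm \tau).
\end{equation}
Step 2: We treat the finite places. Let $\mathcal{F}$ be the pullback to the diagonal of the closure of $U$ in $\XX \times \XX$. Then $i_v(x,Ux) \leq i_v(x,\mathcal{F})$.

Near a cusp, $T_r$ has one piece for each factorization $r = ae$, given by $q_2^e = \zeta q_1^a$ with $\zeta$ a root of unity. By Step 1, the horizontal part of $\mathcal{F}$ is therefore at most $\sum_{ae = r}\min(a,e) \leq \sigma_0(r)\sqrt{r}$ times $\cc_1+\cc_p$.

As for the vertical part, a nontrivial diamond operator contributes nothing, since it moves the cusp $\infty$ in every fiber. A component $\dia{a}S_{r'}$ with $r' > 1$ contributes at most the divisor of the content of the nonzero polynomial $\Phi_{r'}(T,T)$. So the vertical contribution to $i(x,Ux)$ is $O(\sigma(r)\log 2r)$.
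\\
Step 3: Let $z$ be the image of $x$ at an archimedean place, with reduced representative $\tau$. The points of $T_rz$ lie above the points $(a\tau+b)/e$ with $ae = r$ and $0 \leq b < e$. Those with $a \Imm \tau \geq 2e$ satisfy $\rho(z') = (a/e)\rho(z)$. The sum of $\log^+|j(z')|$ over these is $2\pi\sigma(r)\Imm \tau + O(\sigma(r))$, so by (\ref{COHEN}) the sum over the others is $O(\sigma(r)\log 2r)$. Therefore
\[ \sum_{z' \in Uz} \min(\rho(z),\rho(z')) \leq \sum_{ae = r}\min(a,e)\rho(z) + O(\sigma(r)\log 2r). \]
Combine this with (\ref{DIST}) and Lemma \ref{GREEN}b), and average over archimedean places. The average of $\log(p \Imm \tau)$ is $O(\log h)$, so (\ref{FIXED}) follows.
\end{proof}
\noindent
For nonisogenous $x,y \in \YY$ we put
\[ g(x,y) \coloneqq -\dia{x,ty}. \]
This is unchanged when a diamond operator is applied to both points.

\begin{cor}
\label{PAIRS}
\begin{itemize}
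\item[a)] Let $D$ be a plain closed point of degree at most $p/(\log p)^5$. For each $x \in D$ we have
\[ \sum_{y \in D, \ y \neq x} g(x,y) \geq h(D)/14. \]
\item[b)] Let $x,y \in \YY$ be nonisogenous of height at most $h$, where $h \geq p$. For a prime $n < p$,
\[ \sum_{x' \in T_nx, \ y' \in T_ny} g(x',y') \geq (n+1)g(x,y) - \tO(n^2h/p). \]
\end{itemize}
\end{cor}
\begin{proof}
a) The sum is $\dia{x,tx} - \dia{x,tD}$. By Lemma \ref{LOWDEG} and Proposition \ref{HEIGHTS}d), Proposition \ref{DIAGONAL} applies to $x$. By Proposition \ref{KILL} we have $|\dia{x,tD}| \leq p^{-8}\deg(D)\dia{x,x}$.
\\
b) The sum is $-\dia{x,T_n^{\vee}T_nty}$, and $T_n^{\vee}T_n = (n+1) + \dia{n}^{-1}S_{n^2}$. The divisor $\dia{n}^{-1}S_{n^2}ty$ is effective of degree $\tO(n^2p)$, and it does not contain $x$. Apply (\ref{PAZUKI}) and Proposition \ref{HEIGHTS}b).
\end{proof}

\section{Curves on $X_1(p) \times X_1(p)$}
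\noindent
An irreducible complex curve on $X \times X$ is \textbf{special} if it is the closure of the image of the graph of an element of $\GL_2^+(\Q)$. Its noncuspidal points are then isogenous pairs. A $\Q$-irreducible curve is \textbf{general} if none of its geometric components is special or is a fiber of a projection.

For a curve $C$, put $n_1 \coloneqq C \cdot (X \times \{b\})$ and $n_2 \coloneqq C \cdot (\{z\} \times X)$. Let $\|C\|$ be the Hilbert-Schmidt norm of the correspondence $C$ acting on $H^0(X_{/\C},\Omega^1)$, so that $C^2 = 2n_1n_2 - 2\|C\|^2$.

\subsection{A lower bound from the spectral gap}

\begin{prop}
\label{SPECTRAL}
If $C$ contains no fiber and $n_1 \leq p^2/\log p$, then $\|C\|^2 \gg p^2 n_2$.
\end{prop}
\begin{proof}
Step 1: Write $(z,b)$ for a point of $X(\C)^2$. Give $\mathcal{O}(C)$ a smooth metric with Chern form $n_1\mu(z) + n_2\mu(b) + \beta$, where $\beta$ is the harmonic form representing the $H^1 \otimes H^1$ component of $C$. Then $-\int \beta^2 = 2\|C\|^2$. Let $s$ be the canonical section, and put
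\[ \varphi \coloneqq \log|s|^2, \qquad I(b) \coloneqq \int e^{\varphi(z,b)}d\mu(z). \]
On the fiber over $b$, the function $\varphi$ is $-2G(\cdot,C_b)$ plus a constant. Since $n_1\epsilon \ll 1$, Lemma \ref{GREEN}a) and Jensen's inequality give
\begin{equation}
\label{SUP}
\sup_z |s(z,b)|^2 \ll I(b).
\end{equation}
In a local coordinate $b$, put $v \coloneqq \partial\varphi/\partial b$, so that $vs$ is smooth. Let $V(b)$ be the variance of $v$ for the probability measure $|s|^2\mu/I(b)$. Differentiating under the integral gives
\[ \frac{i}{2\pi}\partial\overline{\partial}\log I = \frac{i}{2\pi}V \, db \wedge d\overline{b} - n_2\mu, \qquad \text{so} \qquad n_2 = \frac{i}{2\pi}\int V \, db \wedge d\overline{b}. \]
Away from $C$, the form $\overline{\partial}_z v \wedge db$ is a constant multiple of the $d\overline{z} \wedge db$ part of $\beta$. Hence
\[ i\int \|\overline{\partial}_z v\|^2 \, db \wedge d\overline{b} \ll \|C\|^2, \]
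where the norm in the integrand is the $L^2$ norm on the fiber. It suffices to show that $V \ll p^{-2}\|\overline{\partial}_z v\|^2$ for each $b$.
\\
Step 2: Fix $b$ with $V > 0$, and scale the metric so that $I(b) = 1$. Every smooth section $f$ on the fiber satisfies the Bochner-Kodaira identity
\[ \|\nabla^{1,0}f\|^2 = \|\overline{\partial}f\|^2 + 2\pi n_1\int|f|^2d\mu. \]
Since $|d|f|| \leq |\nabla f|$, inequality (\ref{POINCARE}) gives
\begin{equation}
\label{BOCHNER}
\operatorname{Var}_{\mu}(|f|) \ll p^{-2}\|\overline{\partial}f\|^2 + \frac{1}{\log p}\int|f|^2d\mu.
\end{equation}
Let $v_0$ be $v$ normalized to have mean $0$ and variance $1$. Suppose that $\|\overline{\partial}v_0\|^2 \leq \eta p^2$ for a small absolute constant $\eta$. The four functions
\[ |s|, \quad |v_0s|, \quad |(v_0-1)s|, \quad |(v_0-i)s| \]
have $\mu$-mean squares $1,1,2,2$. By (\ref{SUP}) and (\ref{BOCHNER}) their variances are $O(\eta)$. So at some point they are all within $O(\sqrt{\eta})$ of $1,1,\sqrt{2},\sqrt{2}$. At this point $|v_0|$ is close to $1$, while the real and imaginary parts of $v_0$ are both close to $0$. For small $\eta$ this is absurd.
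\end{proof}

\subsection{An upper bound from Hecke translates}

\begin{lemma}
\label{RIGID}
Let $C$ be general, with $n_1 \leq p^3$. All but $O(\log p)$ primes $\ell$ have the following property: if $S = \dia{a}S_r$ with $\ell \mid r$ and $p \nmid r$, then $C \not\subset (S \times S)C$.
\end{lemma}
\begin{proof}
Step 1: Call an irreducible component $V$ of the preimage of $C$ in $\HH^2$ a branch, and let $\Pi_V$ be its stabilizer in $\Gamma_1(p)^2$. The quotient $\Pi_V \backslash V$ has finite area. Both projections of $\Pi_V$ have finite index in $\Gamma_1(p)$, and the second has index at most $n_1$.

Call $\ell \neq p$ good if the second projection is transitive on $\PP^1(\F_{\ell})$. This says that $X_0(\ell) \ra X(1)$ has irreducible pullback to the corresponding component of $C$. The components are Galois conjugate, so the condition does not depend on $V$. A subgroup of $\Gamma_1(p)$ that fails to surject onto $\SL_2(\F_{\ell})$ for $k$ primes $\ell \neq p$ has index at least $2^k$. So all but $O(\log p)$ primes are good.
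\\
Step 2: Suppose that $\ell$ is good and $C \subset (S \times S)C$. Then $V = (\gamma,\gamma')V'$ for some branches $V,V'$ and primitive integer matrices $\gamma,\gamma'$ of determinant $r$. The stabilizer $\Sigma$ of $V$ in $\operatorname{PSL}_2(\R)^2$ is closed, and it contains both $\Pi_V$ and the conjugate of $\Pi_{V'}$ by $(\gamma,\gamma')$.

Acting through the second factor on the tree of $\operatorname{PGL}_2(\Q_{\ell})$, each of these two groups has exactly one fixed point. The two points differ, because $\ell \mid r$. So the group they generate has no finite orbit, and $\Pi_V$ has infinite index in $\Sigma$. As $\Pi_V \backslash V$ has finite area, $\Sigma$ cannot be discrete.
\\
Step 3: The nonzero Lie algebra of $\Sigma$ is normalized by $\Pi_V$, whose projections are Zariski dense. So its projections to the two factors $\mathfrak{sl}_2$, and its intersections with them, are ideals. The intersections vanish, since $V$ contains no fiber. Thus it is the graph of an automorphism, induced by an isometry $\alpha$ of $\HH$.

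The only orbit of $\Sigma^0$ on $\HH^2$ of real dimension at most $2$ is the graph of $\alpha$. So $V$ is this graph, and $\alpha$ is holomorphic. Since $\Pi_V$ preserves $V$, the element $\alpha$ commensurates $\Gamma_1(p)$ and therefore comes from $\GL_2^+(\Q)$. Then $C$ has a special component, a contradiction.
\end{proof}

\begin{thm}
\label{DEGREE}
Every general curve satisfies $p^2 \lesssim n_1$.
\end{thm}
\begin{proof}
We may assume that $n_1 \leq p^2/\log p$. The algebra $\operatorname{End}_{\Q}(J) \otimes \Q$ is the Hecke algebra \cite{Ribet}, so $C$ acts on each newform $f$ by a scalar $C_f$, and $\|C\|^2 = \sum_f |C_f|^2$. Choose $\ell \ll (\log p)^2$ as in Lemma \ref{RIGID}, and let $S$ be $S_{\ell}$ or $S_{\ell^2}$, with eigenvalues $S(f)$. The curves $C$ and $(S \times S)C$ are defined over $\Q$ and have no common component, so
\[ 0 \leq C \cdot (S \times S)C = 2(\deg S)^2n_1n_2 - 2\sum_f |C_f|^2|S(f)|^2. \]
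Since $S_{\ell}^2 - S_{\ell^2} = (\ell+1)\dia{\ell}$, for each $f$ one of the two choices has $|S(f)| \geq 1$. Thus $\|C\|^2 \ll \ell^4n_1n_2$. Now apply Proposition \ref{SPECTRAL}.
\end{proof}

\section{An Auxiliary Function}

\subsection{Construction}
We say that a nonzero $F \in \Q(X \times X)$, regular away from the cusps, has \textbf{size} $(w,H)$ if at every place $v$ and for all noncuspidal $z,z'$ we have
\[ \log|F(z,z')|_v \leq w\log^+|j(z)|_v + w\log^+|j(z')|_v + H_v. \]
Here $w \in \Z^+$, and $H_v$ is $H$ for archimedean $v$ and $0$ otherwise. Such an $F$ is a section of the pullback of $\mathcal{O}(w,w)$ from $\PP^1 \times \PP^1$. Let $Z(F)$ be the zero divisor of this section.

\begin{prop}
\label{SIEGEL}
There is a function $F$ of size $(w,H)$, with $w \lesssim 1$ and $H \lesssim p$, such that $Z(F) \geq p\,t$. Here a correspondence $S$ is identified with the divisor $\{(z,y) \mid z \in Sy\}$.
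\end{prop}
\begin{proof}
Step 1: Write $t = \sum \gamma_S S$ in terms of irreducible correspondences $S = \dia{a}S_r$, and put $m_S \coloneqq \lceil p\gamma_S \rceil$. By (\ref{HECKE}) and (\ref{COEFF}), the sum of the $\gamma_S$ with a given $r$ is at most $\sum_e \sigma_0(re^2)/(re^2) \ll \sigma_0(r)/r$. Hence $m_S \ll p$ and
\begin{equation}
\label{CONDITIONS}
\sum_S m_S^2 \deg S \ll p^2\sum_{r \leq M^2}\frac{\sigma_0(r)^2\psi(r)}{r^2} + \sum_{m,n \leq M}\sigma(mn) \lesssim p^2.
\end{equation}
Step 2: Let $\kappa = 12w \leq p$. For $\alpha \leq \kappa\nu$ put $f_{\alpha} \coloneqq \sum_f a_{\alpha}(f)f$, where $f$ runs over the newforms of weight $\kappa$ on $\Gamma_1(p)$. By the valence formula these span the new space, whose dimension is $\gg \kappa\nu$. Choose a basis among them. The $n$th coefficient of $f_{\alpha}$, or of any diamond translate of it, is an integer of absolute value at most $\kappa\nu(\alpha n)^{\kappa}$. We seek a nonzero
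\[ \Psi = \sum \lambda_{\alpha\beta}f_{\alpha}(\tau_1)f_{\beta}(\tau_2), \qquad \lambda_{\alpha\beta} \in \Z, \]
that vanishes to order $m_S$ along each $S$.

After a diamond operator is applied to the first variable, $S$ has the branch $\tau_1 = r\tau_2$. If $\Psi$ vanishes to order $k$ there, then the restriction of $(q_1 \partial/\partial q_1)^k\Psi$ to this branch is a modular form of weight $2\kappa+2k$ on $\Gamma_1(p) \cap \Gamma_0(r)$. It is zero once its first $O((\kappa+k)\nu\deg S)$ coefficients are zero.

Imposing this for all $S$ and all $k < m_S$ gives $\tO(\kappa\nu p^2)$ linear equations, by (\ref{CONDITIONS}). Their coefficients are integers of size $\exp(O(p\log p))$. There are $\gg \kappa^2\nu^2$ unknowns, which for a suitable $w \lesssim 1$ is at least twice the number of equations. Siegel's lemma gives a solution with $|\lambda_{\alpha\beta}| \leq \exp(O(p\log p))$.
\\
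Step 3: Put $F \coloneqq p^{2\kappa}\Psi/(\Delta(\tau_1)\Delta(\tau_2))^w$. Up to a root of unity, each $\SL_2(\Z)$-translate of a newform $f$ is either $f$ or $\zeta p^{-\kappa/2}\overline{f}((\tau+b)/p)$. Here $\overline{f}$ is the conjugate newform, $|\zeta| = 1$, and $\zeta p^{\kappa/2}$ is an algebraic integer \cite{AL}.

So the $k$th elementary symmetric function of the translates of $p^{\kappa}f/\Delta^w$ is a polynomial in $j$ of degree at most $kw$ with algebraic integer coefficients. This gives the bound at finite places. On the fundamental domain, the translates of $f$ are bounded by $\sum n^{\kappa}e^{-n/p} \leq p^{O(\kappa)}$, and $|\Delta|^{-1} \ll \max(1,|j|)$. This gives the archimedean bound.
\end{proof}

\begin{lemma}
\label{VANISH}
Let $x,y \in \YY$ be nonisogenous of height at most $h$, where $h \geq p$. If $F(\cdot,y)$ is not identically zero, then
\[ p \, g(x,y) \leq h \cdot \ord_x F(\cdot,y) + \tO(h). \]
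\end{lemma}
\begin{proof}
Write $F(\cdot,y) = \alpha s^k + \cdots$ in a local parameter $s$ at $x$, with $\alpha \neq 0$. We have
\[ \dv F(\cdot,y) = kx + p\,ty + R - w \, j^*\infty, \]
where $R$ is an effective real divisor of degree at most $w\nu$ that does not contain $x$. We claim that at each place
\[ -\log|\alpha|_v \geq k \, i_v(x,x) + p \, i_v(x,ty) - w\log^+|j(x)|_v - w\log^+|j(y)|_v - e_v, \]
with $e_v = 0$ for finite $v$ and $e_v = H + \epsilon w\nu + O(w)$ otherwise.

At a finite place, the size bound shows that $\log|F(\cdot,y)|_v \leq w\log^+|j(y)|_v$ at the generic point of the fiber of $\XX$. This bounds the vertical part of the divisor from below, and $i_v(x,R) \geq 0$. At an archimedean place, use (\ref{POISSON}), the size bound and Lemma \ref{GREEN}a).

Summing over $v$ gives $p \, i(x,ty) \leq -k \, i(x,x) + \tO(h)$. By Proposition \ref{HEIGHTS} and (\ref{PAZUKI}), we have $-i(x,x) \leq h$ and $i(x,ty) = g(x,y) + \tO(h/p)$.
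\end{proof}

\subsection{A second function}
For a prime $\ell \neq p$, put
\[ F_{\ell}(x,y) \coloneqq \prod_{x' \in T_{\ell}x, \ y' \in T_{\ell}y} F(x',y'). \]

\begin{lemma}
\label{COPRIME}
There is a prime $\ell \lesssim 1$ such that $F_{\ell}$ vanishes on no general component of $Z(F)$. The function $F_{\ell}$ has size $(w',H')$, with $w' \lesssim 1$ and $H' \lesssim p$.
\end{lemma}
\begin{proof}
The divisor $Z(F)$ has $n_1 = w\nu$, so by Theorem \ref{DEGREE} it has $\tO(1)$ general components $C_i$. Discard the $\tO(1)$ primes that Lemma \ref{RIGID} excludes for some $C_i$.

Every $\Q$-component of $(T_{\ell} \times T_{\ell})C_i$ is general. So if $F_{\ell}$ vanishes on $C_i$, then $C_k \subset (T_{\ell} \times T_{\ell})C_i$ for some $k$. If one pair $(i,k)$ occurred for two remaining primes $\ell \neq \ell'$, we would have $C_i \subset (S \times S)C_i$ with $S = T_{\ell'}^{\vee}T_{\ell} = \dia{\ell'}^{-1}S_{\ell\ell'}$. This contradicts Lemma \ref{RIGID}. Hence only $\tO(1)$ primes fail. The size bound follows from (\ref{COHEN}).
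\end{proof}

\subsection{Counting pairs}

\begin{thm}
\label{GCD}
There is a Galois-stable set $B$ of noncuspidal points of $X(\overline{\Q})$, with $\sum_{x \in B}h(x) \lesssim p^3$, having the following property. Let $\mathcal{P}$ be a finite set of nonisogenous pairs $(x,y)$ in $(\YY \setminus B)^2$ such that $h(x) \geq p$ and $h(y) \leq 2h(x)$. Then
\[ \sum_{(x,y) \in \mathcal{P}} g(x,y) \leq \tO\bigg( p^4 + \frac{1}{p}\sum_{(x,y) \in \mathcal{P}}h(x) \bigg). \]
\end{thm}
\begin{proof}
Step 1: Let $\LL_1,\LL_2$ be the pullbacks to $X \times X$ of $\mathcal{O}(1)$ on the two $j$-lines, with the adelic metrics that define the Weil height. We use three standard facts about their intersection numbers \cite{Zhang}.
\begin{itemize}
\item Heights of effective cycles are nonnegative.
\item Products containing $\LL_1^2$ or $\LL_2^2$ vanish.
\item Cut an effective cycle properly by a function of size $(w,H)$. The height of the result is at most the height obtained by intersecting with $w(\LL_1+\LL_2)$, plus $H$ times the corresponding degree of the cycle.
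\end{itemize}
Thus $\LL_1\LL_2 Z(F) \leq H\nu^2$ and $\LL_1\LL_2Z(F_{\ell}) \leq H'\nu^2$, with $\ell$ as in Lemma \ref{COPRIME}.

Let $B$ be the set of noncuspidal $x$ such that $\{x\} \times X$ or $X \times \{x\}$ lies in $Z(F) + Z(F_{\ell})$. Such a fiber contributes $\nu h(x)$ to one of these heights, so $\sum_B h(x) \leq \nu(H+H') \lesssim p^3$.

Let $C$ be the part of $Z(F)$ supported on general curves, with its multiplicities. It meets $Z(F_{\ell})$ properly, so
\begin{equation}
\label{BEZOUT}
\LL_1 \cdot (C \cdot Z(F_{\ell})) \leq w'\LL_1\LL_2C + H'w\nu^2 \leq \nu^2(w'H+wH') \lesssim p^5.
\end{equation}
Step 2: For $(x,y) \in \mathcal{P}$, put $k \coloneqq \ord_xF(\cdot,y)$ and $k' \coloneqq \ord_xF_{\ell}(\cdot,y)$. Only general components of $Z(F)$ pass through $(x,y)$. The local intersection number of $C$ and $Z(F_{\ell})$ there is thus the colength of the ideal $(F,F_{\ell})$. Restricting to $X \times \{y\}$ shows that it is at least $\min(k,k')$. So (\ref{BEZOUT}) gives
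\[ \sum_{\mathcal{P}} \min(k,k')h(x) \lesssim p^5. \]
Step 3: Lemma \ref{VANISH} gives $p\,g(x,y) \leq 3k\,h(x) + \tO(h(x))$. Since $T_{\ell}$ is \'etale, $k'$ is the sum of $\ord_{x'}F(\cdot,y')$ over $x' \in T_{\ell}x$ and $y' \in T_{\ell}y$. These points have height at most $3h(x)$, so Lemma \ref{VANISH} and Corollary \ref{PAIRS}b) give
\[ (\ell+1)p\,g(x,y) \leq 3k'h(x) + \tO(h(x)). \]
Therefore $p\,g(x,y) \leq 3\min(k,k')h(x) + \tO(h(x))$. Summing over $\mathcal{P}$ completes the proof.
\end{proof}

\section{Proofs of the Main Results}

\subsection{Proof of Theorem \ref{COUNT}}
Let $A_0$ be a large constant, and suppose that $d \leq p/(\log p)^{2A_0}$ and $R \geq 1$. The exponents implicit in $\lesssim$ below do not depend on $A_0$. Put
\[ d_i \coloneqq \deg D_i, \qquad h_i \coloneqq h(D_i), \qquad W \coloneqq \sum_i d_ih_i, \qquad N \coloneqq \frac{p}{d(\log p)^{A_0}} \geq (\log p)^{A_0}. \]
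By Proposition \ref{HEIGHTS}d) we have $d_ih_i \gg p^2$ for each $i$.
\\ \\
Step 1: A \textbf{block} is a divisor $T_n\dia{a}D_i$, where $n \in (N,2N]$ is prime, $a \in \F_p^{\times}/\{\pm 1\}$ and $1 \leq i \leq R$. Its \textbf{weight} is $d_ih_i$. Each block is Galois stable, and its points lie in $\YY$ and have height $h_i + O(\log p)$.

The blocks are reduced and pairwise disjoint. Indeed, the isogeny class of a point $x'$ of a block determines $i$ and the point $x \in D_i$ from which $x'$ comes. As there is no CM, the cyclic isogeny between the two curves is unique up to sign, and it determines $n$ and $a$.
\\ \\
Step 2: The total weight of the blocks is $\gg WpN/\log p \gg p^3(\log p)^{A_0-1}$. A block that meets $B$ contains at least $d_i$ points of $B$, so the total weight of such blocks is $\lesssim p^3$. If $A_0$ is large, the blocks that avoid $B$ thus have total weight $W' \gg WpN/\log p$.
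\\ \\
Step 3: Let $\mathcal{P}$ be the set of nonisogenous pairs that lie in a common block avoiding $B$. By both parts of Corollary \ref{PAIRS}, the pairs in a block contribute at least
\[ \frac{(n+1)d_ih_i}{14} - \tO\left(\frac{n^2d_i^2h_i}{p}\right) \]
to $\sum_{\mathcal{P}} g(x,y)$. They contribute $O(n^2d_i^2h_i)$ to $\sum_{\mathcal{P}} h(x)$. So Theorem \ref{GCD} gives
\[ NW' \lesssim p^4 + \frac{Nd}{p} \cdot NW'. \]
Since $Nd/p = (\log p)^{-A_0}$, for large $A_0$ the last term may be absorbed into the left side. We conclude that
\[ W \lesssim p^3/N^2 = pd^2(\log p)^{2A_0}. \]
Theorem \ref{COUNT} follows on taking $A$ large enough. \qed

\subsection{Proof of Theorem \ref{MAIN}}
The assertion is trivial if $p$ is bounded or $Z > p/(\log p)^A$, so assume otherwise. The degree of a plain point is the number of conjugates of its isogeny class. Thus plain points of different degrees are not isogenous.

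Let $\mathcal{N}$ be the set of degrees of plain points. By Theorem \ref{COUNT}, for all $Z' \leq Z$ it has $O(Z'^2(\log p)^A/p)$ elements up to $Z'$. By Lemma \ref{PLAIN}, every $d$ that we are counting is a multiple of an element of $\mathcal{N}$. Summing over dyadic ranges, the number of such $d$ is at most
\[ \sum_{e \in \mathcal{N}, \ e \leq Z} \frac{Z}{e} \ll \frac{Z^2(\log p)^A}{p}. \]
\qed

\subsection{Proof of Corollary \ref{MAINCOR}}
For a), divide by the number of primes up to $Z$, which is $\gg Z/\log p$.

For b), observe that the set in Theorem \ref{MAIN} is empty unless $p \ll Z^2(\log p)^A$, which forces $p \ll Z^3$. Hence
\[ \sum_{d \leq Z, \ d \text{ prime}} \# S(d) \ll Z^2\sum_{p \ll Z^3}\frac{(\log p)^A}{p} \ll Z^2(\log Z)^A. \]
So only $O(Z/(\log Z)^2)$ primes $d \in (Z/2,Z]$ have $\# S(d) > d(\log d)^{A+2}$. \qed

\subsection{Comments}
\label{COMMENTS}
Theorem \ref{COUNT} confines a plain point of degree $d \leq p/(\log p)^A$ to the range of heights
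\[ p^2/d \ll h \ll pd(\log p)^A. \]
This range is empty for $d$ up to about $\sqrt{p}$. For larger $d$ we show that the possible exceptions are few, but we do not show that there are none. To do so by this method, one would have to improve the term $p^4$ in Theorem \ref{GCD} by a factor of about $d^2/p$.
\\ \\
The condition on $d$ in Theorem \ref{MAIN} is used only in Lemma \ref{PLAIN}. Without it, a point may have isogenous conjugates. The resulting pairs lie on special curves, along which $F$ may vanish, and Theorem \ref{GCD} says nothing about them.

\end{document}
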